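\documentclass[pre,onecolumn]{revtex4}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newcommand{\pf}{\noindent{\it Proof.}\ }
\newcommand{\eop}{\hfill$\Box$\medskip}

\begin{document}

\title{Band and Gap Statistics of the Fibonacci Model at Every Coupling}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the level statistics of the off-diagonal and diagonal Fibonacci chains at every nonzero coupling, with proofs. The logarithms of the band widths of the $\ell$-th periodic approximant obey a Gaussian local limit law with variance proportional to $\ell$, down to exponentially small bins. The widths $w$ normalized by their mean have no nondegenerate limit distribution. On a fixed range of $w$ they follow a decreasing power law whose amplitude is exponentially small in $\ell$. The number of gaps longer than $s$ is $c\,s^{-D}[1+O(s^{\epsilon})]$, where $D$ is the Hausdorff dimension of the spectrum. In an approximant this law ends in an error-function cutoff. These results replace the laws extrapolated numerically by Naka, Ino and Kohmoto. They rest on an exact formula for the twist of the trace map at an orbit of period two.
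\end{abstract}

\maketitle

\section{Introduction}

In one dimension a periodic medium has extended states and a random medium has localized ones. A quasiperiodic chain can be critical: its states are of neither kind, and its spectrum is a Cantor set of zero measure \cite{HirKoh}. Such a spectrum is approached through periodic approximants. Its level statistics is described by the distribution $P_B(w)$ of the band widths divided by their mean, and by the distribution $P_G(s)$ of the gap lengths. Both have been studied numerically for the critical Harper model \cite{Harper}.

The Fibonacci model \cite{KKT} is critical at every coupling. Naka, Ino and Kohmoto \cite{NIK} computed its two distributions and extrapolated them to
\begin{equation}
P_B(w)\sim w^{\alpha}\ \ (w\to0),\qquad P_B(w)\sim e^{-\beta w}\ \ (w\to\infty),\qquad P_G(s)\sim s^{-\delta}\ \ (s\to0),
\label{nik}
\end{equation}
with $\alpha,\beta>0$ and fitted values $\delta<1$. They concluded that the spectrum differs from the multi-scale Cantor sets, which have log-normal band widths and $\delta=1+D$. Earlier, Pi\'echon, Benakli and Jagannathan \cite{PBJ} had obtained $\delta=1+D$ and a binomial law for the widths from an approximate renormalization group for strong modulation.

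The rigorous results known to us concern exponents. Damanik, Embree, Gorodetski and Tcheremchantsev \cite{DEGT} estimated the band widths at large coupling up to exponential factors. Damanik, Gorodetski and Yessen \cite{DGY} proved at every coupling that the spectrum is a dynamically defined Cantor set, and expressed its exponents by thermodynamic formalism. This determines the number of gaps longer than $s$ up to a bounded factor. It leaves open whether that factor converges or oscillates.

We obtain sharp asymptotics for both distributions at every coupling. Theorem~\ref{band} is a local limit law for the band widths, and shows that the limit $P_B$ in (\ref{nik}) does not exist. Theorem~\ref{gap} gives the gap count with a limiting constant and a power-saving error, so that $\delta=1+D$. Theorem~\ref{cut} gives the finite-size form of the gap law.

The method has several sources. Renewal theory counts the gaps of a dynamically defined Cantor set if a non-lattice condition can be verified \cite{Lalley}. Power-saving errors follow from Dolgopyat's method \cite{Dol}, which Naud \cite{Naud} applied to analytic expanding maps. That theorem does not apply here, because the expanding map behind the Fibonacci spectrum is known only to be $C^{1+\alpha}$. Tsujii and Zhang \cite{TZ} showed how roughness of the invariant foliations can itself supply the needed oscillation. Leclerc \cite{Lec} brought this idea to area-preserving surface maps, using the Anosov cocycle \cite{HK}, and applied it to Fourier decay of the Fibonacci density of states at weak coupling. We compute that obstruction exactly at every coupling, and give a direct proof of the transfer operator estimate that we need.

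Section II describes the model. Section III states the level statistics and derives it from one estimate on partition functions. Section IV compares the results with multi-scale Cantor sets, and Sec.~V concludes. The Appendices prove the estimate.

\section{The Fibonacci Model and Its Trace Map}

Consider the chain
\begin{equation}
t_{i+1}\psi_{i+1}+t_i\psi_{i-1}+\epsilon_i\psi_i=E\psi_i ,
\end{equation}
modulated by the Fibonacci words $S_0=b$, $S_1=a$, $S_{\ell+1}=S_\ell S_{\ell-1}$. The length of $S_\ell$ is the Fibonacci number $F_\ell$. In the \emph{off-diagonal model}, studied in \cite{NIK}, $\epsilon_i=0$ and the hopping takes two distinct positive values $t_a,t_b$. In the \emph{diagonal model}, $t_i=1$, $\epsilon_a=\lambda>0$ and $\epsilon_b=0$. Everything below holds for both.

Let $\Sigma$ be the spectrum of the infinite chain, and $\Sigma_\ell$ that of the periodic chain with unit cell $S_\ell$. Let $x_\ell(E)$ be half the trace of the transfer matrix over $S_\ell$. By Floquet theory the polynomials $x_\ell\pm1$ have only real zeros, and $\Sigma_\ell=\{|x_\ell|\le1\}$ consists of $F_\ell$ bands. The traces are generated by the Kohmoto-Kadanoff-Tang map \cite{KKT}:
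\begin{equation}
T(x,y,z)=(2xy-z,x,y),\qquad (x_\ell,x_{\ell-1},x_{\ell-2})=T^{\ell-1}\gamma(E).
\end{equation}
For the two models the line of initial conditions is
\begin{equation}
\gamma(E)=\Big(\frac{E}{2t_a},\frac{E}{2t_b},\frac{t_a^2+t_b^2}{2t_at_b}\Big)
\qquad\text{or}\qquad
\gamma(E)=\Big(\frac{E-\lambda}2,\frac E2,1\Big).
\end{equation}
It lies on the smooth invariant surface
\begin{equation}
S:\quad x^2+y^2+z^2-2xyz-1=I>0,
\end{equation}
where $I=(t_a/t_b-t_b/t_a)^2/4$ or $I=\lambda^2/4$. The map $T$ changes the sign of the area form $\Omega=dx\wedge dy/(xy-z)$ of $S$.

We use three known facts, valid for every $I>0$.
\begin{itemize}
\item[(F1)] The set $\Lambda$ of points of $S$ with bounded orbit is a Cantor set. It is a locally maximal, transitive hyperbolic set of $T$ \cite{Hyp}.
\item[(F2)] The spectrum $\Sigma$ has measure zero. It consists of the $E$ for which $\gamma(E)$ has a bounded forward orbit, that is, lies on the stable lamination of $\Lambda$ \cite{Suto}.
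\item[(F3)] The line $\gamma$ is transverse to this lamination (\cite{DGY}, Theorem 1.5; \cite{FTY}, Theorem 2.1).
\end{itemize}

The map is in fact mixing on $\Lambda$. There is an orbit of period two (Appendix~\ref{A}), so the only alternative is that $T$ exchanges two halves of $\Lambda$, on each of which $T^2$ is mixing. The three symmetries that flip the signs of two coordinates commute with $T^3$, so each would preserve or exchange the halves. They are conjugate under $T$ and one is the product of the other two, so all would preserve them. But $T^3$ maps $(0,0,\sqrt{1+I})\in\Lambda$ to $(0,0,-\sqrt{1+I})$, its image under such a symmetry. This is a contradiction.

Let $P(t)$ be the topological pressure of $-t\ln\|DT|_{E^u}\|$ on $\Lambda$, where $E^u$ is the unstable direction. It is analytic and decreasing, and depends on the model only through $I$. By Bowen's formula its zero is the Hausdorff dimension $D\in(0,1)$ of $\Sigma$ \cite{MM,DGY}. We put
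\begin{equation}
\chi(t)=-P'(t),\qquad \sigma^2(t)=P''(t).
\end{equation}

Below, $c,C,\epsilon>0$ and $\theta\in(0,1)$ are constants that depend on the model and may change from line to line. Two quantities are comparable, written $\asymp$, if their ratio lies between $c$ and $C$. The following description of the spectrum is proved in Appendix~\ref{C}.

\begin{lemma}\label{cells}
The set $\Sigma$ is the intersection of nested finite families of disjoint closed intervals, the cells of generation $n=0,1,\dots$. Each cell meets $\Sigma$. Say that a gap of $\Sigma$ has generation $n$ if it lies in a cell of generation $n$ but in none of generation $n+1$, and give generation $-1$ to the finitely many gaps that lie in no cell.
\begin{itemize}
\item[(a)] A cell lying $k$ generations below another is shorter by a factor between $c^{k+1}$ and $C\theta^k$. A gap of generation $n\ge0$ is comparable to its cell of generation $n$.
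\item[(b)] There are constants $\ell_0,M_0$ such that, for large $\ell$ and $n=\ell-\ell_0$, each band of $\Sigma_\ell$ lies in a cell of generation $n$ and is comparable to it. Every cell of generation $n-M_0$ contains a band.
\end{itemize}
\end{lemma}

\section{Level Statistics}

Write $N_{(\mu,\sigma^2)}$ for the Gaussian density, and $\Phi$ for the standard normal distribution function. We denote band widths by $W$ and gap lengths by $s$. Let $Z_n(\zeta)$ be either $\sum W^\zeta$ over the bands of $\Sigma_n$, or $\sum s^\zeta$ over the gaps of $\Sigma$ of generation $n$. Our results follow from the next estimate, proved in Appendix~\ref{D}.

\begin{proposition}\label{Z}
We have $\sigma^2(t)>0$ for all real $t$. Let $\zeta=t+i\omega$, with $t$ in a compact interval. For every sufficiently small $\omega_0>0$ there is $\epsilon>0$ such that
\begin{align}
Z_n(\zeta)&=C_\bullet(\zeta)\,e^{nP(\zeta)}+O\big(e^{n(P(t)-\epsilon)}\big), &&|\omega|\le\omega_0,\label{small}\\
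Z_n(\zeta)&=O\big(|\omega|^{C}e^{n(P(t)-\epsilon)}\big), &&|\omega|\ge\omega_0.\label{large}
\end{align}
Here $C_\bullet$, equal to $C_B$ for bands and $C_G$ for gaps, is holomorphic and is positive on the real axis.
\end{proposition}

\subsection{Band widths}

\begin{theorem}\label{band}
Let $t$ lie in a compact interval. There is $\epsilon>0$ such that the bands of $\Sigma_\ell$ satisfy
\begin{equation}
\sum_{y\le-\ln W\le y+h}W^t=C_B(t)\,e^{\ell P(t)}\,h\,\Big[N_{(\ell\chi(t),\,\ell\sigma^2(t))}(y)+O(1/\ell)\Big],
\label{llt}
\end{equation}
uniformly for $y\in\mathbb R$ and $e^{-\epsilon\ell}\le h\le1$. The same holds for the gaps of generation $\ell$, with $C_G$ in place of $C_B$.
\end{theorem}

\pf Let $\nu$ be the measure with mass $W^te^{-\ell P(t)}$ at each point $-\ln W$. Let $\phi\ge0$ be smooth, supported in $[-1,1]$ and of integral one. Put $\phi_\delta(y)=\phi(y/\delta)/\delta$ with $\delta=e^{-2\epsilon'\ell}$. The density of $\nu*\phi_\delta$ is
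\[
\frac1{2\pi}\int Z_\ell(t+i\omega)\,e^{-\ell P(t)}\,\hat\phi(\delta\omega)\,e^{i\omega y}\,d\omega .
\]
By (\ref{large}), the range $|\omega|\ge\omega_0$ contributes $O(\delta^{-C-1}e^{-\epsilon\ell})$. This is exponentially small if $\epsilon'$ is small.

On $|\omega|\le\omega_0$ we use (\ref{small}) and $P(t+i\omega)-P(t)=-i\chi\omega-\sigma^2\omega^2/2+O(|\omega|^3)$. Replacing the first three factors of the integrand by $C_B(t)e^{-i\ell\chi\omega-\ell\sigma^2\omega^2/2}$ costs at most
\[
C\int(|\omega|+\ell|\omega|^3)e^{-\ell\sigma^2\omega^2/4}d\omega+O(e^{-\epsilon\ell})=O(1/\ell).
\]
So the density is $C_B(t)N_{(\ell\chi,\ell\sigma^2)}(y)+O(1/\ell)$.

Now $\nu([y,y+h])$ lies between the $\nu*\phi_\delta$ masses of $[y+\delta,y+h-\delta]$ and $[y-\delta,y+h+\delta]$. The derivative of the Gaussian is $O(1/\ell)$, so (\ref{llt}) follows for $h\ge e^{-\epsilon'\ell}$. The proof for gaps is the same. \eop

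At $t=0$ the theorem says that the widths are log-normal with variance $\ell\sigma^2(0)$. Other values of $t$ count the atypical bands, including the prefactor. In particular they give the distribution $P_B^{(\ell)}$ of $w=W/\overline W$, where $\overline W$ is the mean width.

\begin{corollary}\label{cor}
Let $t_*\in(0,1)$ solve $\chi(t_*)=P(0)-P(1)$, and put
\[
\kappa_*=(1-t_*)P(0)+t_*P(1)-P(t_*)>0 .
\]
There is $c_B>0$ such that, for fixed $0<w_1<w_2<\infty$,
\begin{equation}
\int_{w_1}^{w_2}P_B^{(\ell)}(w)\,dw=c_B\,\frac{e^{-\kappa_*\ell}}{\sqrt\ell}\left[\int_{w_1}^{w_2}\frac{dw}{w^{1+t_*}}+O(\ell^{-1/2})\right].
\label{pb}
\end{equation}
The distribution $P_B^{(\ell)}$ converges to the point mass at $w=0$. No other normalization of $W$ gives a limit with mass in $(0,\infty)$.
\end{corollary}

\pf Strict convexity of $P$ gives a unique $t_*$, and gives $\kappa_*>0$. By (\ref{small}),
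\[
\overline W=Z_\ell(1)/Z_\ell(0)=c\,e^{-\ell\chi(t_*)}[1+O(e^{-\epsilon\ell})].
\]
Thus $w\in[w_1,w_2]$ means that $-\ln W$ is within a bounded distance of $\ell\chi(t_*)$. Apply (\ref{llt}) with $t=t_*$ on bins of width about $1/\ell$. Multiply by $W^{-t_*}=(w\overline W)^{-t_*}$, sum over the bins, and divide by $F_\ell=Z_\ell(0)$. This gives (\ref{pb}).

By (\ref{llt}) at $t=0$, all but a vanishing fraction of the bands have $-\ln W=\ell\chi(0)+o(\ell)$. Since $\chi(0)>\chi(t_*)$, these bands have $w\to0$. Also, any interval of $\ln W$ of fixed length holds only a fraction $O(\ell^{-1/2})$ of the bands. \eop

\subsection{Gaps}

Let $\mathcal N(s)$ and $\mathcal N_\ell(s)$ be the numbers of bounded gaps of $\Sigma$ and of $\Sigma_\ell$ that are longer than $s$.

\begin{theorem}\label{gap}
With $c_G=C_G(D)/(D\chi(D))>0$, there is $\epsilon>0$ such that
\begin{equation}
\mathcal N(s)=c_G\,s^{-D}\,[1+O(s^\epsilon)]\qquad(s\to0).
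\label{ng}
\end{equation}
The $s$-neighborhood of $\Sigma$ has length $c_G(2s)^{1-D}(1-D)^{-1}[1+O(s^\epsilon)]$. In particular, $\Sigma$ is Minkowski measurable.
\end{theorem}

\pf Let $Y(\zeta)=\sum s'^{\,\zeta}$, summed over all gap lengths $s'$. Up to finitely many terms this is $\sum_nZ_n(\zeta)$. Take $\omega_0$ so small that $e^{P(\zeta)}=1$ has only the solution $\zeta=D$ in $|\zeta-D|\le2\omega_0$. Then take $\epsilon_1<\min(\omega_0,D)$ so small that $P(D-\epsilon_1)<\epsilon/2$.

By Proposition~\ref{Z}, $Y$ continues to ${\rm Re}\,\zeta\ge D-\epsilon_1$. It is $O(|\omega|^C)$ for large $|\omega|$. Near the real axis it is $C_G(\zeta)/(1-e^{P(\zeta)})$ plus a holomorphic function. Its only pole is therefore $D$, with residue $C_G(D)/\chi(D)$.

Let $H_\delta=1_{[0,\infty)}*\phi_\delta$ and $\tilde\phi(\zeta)=\int e^{-\zeta y}\phi(y)dy$. Laplace inversion and a shift of the contour to ${\rm Re}\,\zeta=D-\epsilon_1$ give
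\[
\sum_{s'}H_\delta\Big(\ln\frac{s'}s\Big)=\frac1{2\pi i}\int_{{\rm Re}\,\zeta=1}Y(\zeta)s^{-\zeta}\tilde\phi(\delta\zeta)\frac{d\zeta}\zeta
=c_Gs^{-D}\big[1+O(\delta)+O(\delta^{-C-1}s^{\epsilon_1})\big].
\]
The left side lies between $\mathcal N(se^{\delta})$ and $\mathcal N(se^{-\delta})$. The choice $\delta=s^{\epsilon_1/(C+2)}$ proves (\ref{ng}). Since $\Sigma$ has measure zero, its $s$-neighborhood has length $2s+\int_0^{2s}\mathcal N(s')ds'$. \eop

A histogram of the gaps therefore has density proportional to $s^{-1-D}$, even with bins of relative width $s^{\epsilon/2}$. In an approximant the law holds down to $s\approx e^{-\ell\chi(D)}$, in the following sense.

\begin{theorem}\label{cut}
As $\ell\to\infty$ and $s\to0$, at any relative rate,
\begin{equation}
\mathcal N_\ell(s)=c_G\,s^{-D}\left[\Phi\!\left(\frac{\ell\chi(D)+\ln s}{\sigma(D)\sqrt\ell}\right)+o(1)\right].
\label{erf}
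\end{equation}
\end{theorem}

\pf Put $L=-\ln s$, $\chi=\chi(D)$ and $\sigma=\sigma(D)$. Apply (\ref{llt}) at $t=D$ on bins of width $1/n$. It shows that the number of gaps of $\Sigma$ of generation $n$ that are longer than $s$ is
\[
D^{-1}C_G(D)\,s^{-D}\big[N_{(n\chi,n\sigma^2)}(L)+O(1/n)\big].
\]
The sum over $|n-L/\chi|\le L^{2/3}$ is a Riemann sum, and equals $c_Gs^{-D}[1+o(1)]$. By Theorem~\ref{gap}, all other generations contribute $o(s^{-D})$. Stopping the sum at $k=\ell-O(1)$ shows that the gaps of $\Sigma$ of generation at most $k$ are counted by the right side of (\ref{erf}).

Fix a large $M$ and take $k=\ell-\ell_0-M$. The gaps of $\Sigma_\ell$ that lie in no cell of generation $k+1$ correspond one to one to the gaps of $\Sigma$ of generation at most $k$, since both are indexed by pairs of consecutive cells of generation $k+1$. By Lemma~\ref{cells}(b), corresponding endpoints lie in the same cell of generation $\ell-\ell_0-M_0$. By part (a), the ratio of corresponding lengths is $1+O(\theta^M)$.

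Any other gap of $\Sigma_\ell$ lies in a cell of generation $k+1$. It is then at most $C_M$ times longer than the band on its left. By (\ref{llt}) at $t=D$, there are $O_M(s^{-D}\ell^{-1/2})$ bands wider than $s/C_M$. Take the limit in $\ell$ and $s$, and then let $M\to\infty$. \eop

\section{Comparison with Multi-Scale Cantor Sets}

A multi-scale Cantor set is made by repeatedly replacing each interval by subintervals with fixed ratios $r_1,\dots,r_k$. Reference~\cite{NIK} derives for these sets a log-normal law with linearly growing variance, and the relation $\delta=1+D$. Theorems~\ref{band} and \ref{gap} show that the Fibonacci model obeys the same two laws, as the approximate theory of \cite{PBJ} suggests.

The theorems also suggest how the fits (\ref{nik}) could arise. Near $W=e^{-\ell\chi(t)}$, Eq.~(\ref{llt}) gives a density locally proportional to $W^{-1-t}$. Among the narrow bands, $t<-1$, one thus sees an increasing power whose exponent depends on the range of the fit. For the gaps at $I=9/16$, Ref.~\cite{NIK} finds $\delta=0.689$ and quotes $D\approx0.685$. Both $\mathcal N(s)$ and the count per logarithmic bin have exponent $D$, so the fit may have measured one of these. We have not repeated the numerical work, and offer this only as a possible explanation.

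The real difference lies in the fine structure: \emph{no multi-scale Cantor set obeys (\ref{llt}) or (\ref{ng})}. Its widths at step $n$ take only polynomially many values, so most exponentially small bins are empty. For the gaps we recall a known argument \cite{LvF}. If the gaps of the first step have lengths $g_j$, then
\[
Y(\zeta)=\frac{\sum_jg_j^\zeta}{1-\sum_jr_j^\zeta}.
\]
By Dirichlet's approximation theorem there is a sequence $\omega\to\infty$ along which all $r_j^{i\omega}$ and $g_j^{i\omega}$ tend to $1$. Hurwitz's theorem then gives poles of $Y$ arbitrarily close to $D+i\omega$. But (\ref{ng}), inserted in $Y(\zeta)=\zeta\int_0^\infty\mathcal N(s)s^{\zeta-1}ds$, would leave $D$ as the only pole in ${\rm Re}\,\zeta>D-\epsilon$.

The Fibonacci spectrum is more regular because its scaling ratios vary with position. This is caused by the following nonlinearity of the trace map. By Moser's theorem \cite{Moser}, an analytic area-preserving map near a saddle with positive multipliers has analytic area-preserving coordinates in which it reads
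\begin{equation}
(\xi,\eta)\mapsto\big(\xi e^{\mu(\xi\eta)},\ \eta e^{-\mu(\xi\eta)}\big),\qquad \mu(\xi\eta)=\mu_0+\Theta\,\xi\eta+\cdots .
\label{moser}
\end{equation}
The coefficient $\Theta$ is the twist, or first Birkhoff invariant.

\begin{proposition}\label{twist}
For every $I>0$ the map $T^2$ has a fixed point $p_*\in\Lambda$ with $2\cosh\mu_0=2+\sqrt{25+16I}$ and $\Theta\ne0$.
\end{proposition}

\section{Conclusion}

We have determined the band-width and gap statistics of the Fibonacci model at every coupling. The widths are log-normal with growing variance, and after normalization by the mean they follow the power law (\ref{pb}) with a vanishing amplitude. The gaps have exponent $1+D$, with no log-periodic modulation and with the finite-size cutoff (\ref{erf}). All exponents are given by $P(t)$, so they depend only on $I$, as observed for the fitted indices in \cite{NIK}. We do not obtain closed forms for the amplitudes or a numerical value for $\epsilon$.

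\appendix

\section{The twist at the orbit of period two}\label{A}

We prove Proposition~\ref{twist} in a real form of the shear coordinates of the one-holed torus \cite{CF}. Let $\kappa>1$ satisfy $\kappa-1/\kappa=2\sqrt I$. Put $h(p)=p-1/p$, and define
\[
\Psi_\kappa(p,q)=\frac12\left(\frac\kappa q-\frac{pq\,h(p)}\kappa,\ \ -q\,h(p)-\frac1{pq},\ \ \frac p\kappa+\frac{\kappa\,h(q)}{pq}\right).
\]
Expanding the products shows that $(x,y,z)=\Psi_\kappa(p,q)$ satisfies
\[
x^2+y^2+z^2-2xyz=\tfrac14(\kappa+1/\kappa)^2,\qquad
\frac{\partial(x,y)}{\partial(\ln|p|,\ln|q|)}=xy-z,\qquad
T\Psi_\kappa(p,q)=\Psi_{-1/\kappa}\big(q\,h(p)/\kappa,\ p\big).
\]
These identities hold for all $\kappa\ne0$. So $\Psi_\kappa$ maps into $S$, and $(\ln|p|,\ln|q|)$ are local area-preserving coordinates. With $p=e^v$ and $q=-e^u$, the map $T^2$ becomes
\[
u'=u+f(v),\quad v'=v+g(u'),\qquad f(v)=\ln\frac{2\sinh v}{\kappa},\quad g(u)=\ln(2\kappa\sinh u).
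\]
Its fixed point, $2\sinh v=\kappa$ and $2\sinh u=1/\kappa$, defines $p_*$. Move the origin there and write $f=f_1v+f_2v^2+f_3v^3+\cdots$, and similarly for $g$. Then
\[
f_1=\sqrt{1+4\kappa^{-2}},\qquad g_1=\sqrt{1+4\kappa^2},\qquad f_2=\tfrac12(1-f_1^2),\qquad f_3=-\tfrac13f_1(1-f_1^2).
\]
The same formulas give $g_2,g_3$ in terms of $g_1$. The linear part has trace $2+m$, where
\begin{equation}
m=f_1g_1=\sqrt{25+16I},\qquad f_1^2+g_1^2=m^2-15 .
\label{m}
\end{equation}

By (\ref{moser}), nearby orbits are convergent series in $\xi e^{n\mu}$ and $\eta e^{-n\mu}$. Grouping terms, write $u_n=\sum_ka_ke^{k\mu n}$ and $v_n=\sum_kb_ke^{k\mu(n+1/2)}$. With $s_k=2\sinh(k\mu/2)$, the equations say that $s_ka_k$ is the $k$-th coefficient of $f(v_n)$, and that $s_kb_k$ is that of $g(u_n)$.

Choose $\xi,\eta$ so that $a_{\pm1}=\varepsilon$ to first order. Then $\xi\eta$ is a nonzero multiple of $\varepsilon^2$. To leading order $s_1^2=m$, $s_2^2=m(m+4)$ and $b_{\pm1}=\pm\nu\varepsilon$, with $\nu^2=g_1/f_1$. The equations for $k=0$ and $k=2$ give
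\[
a_0=-\frac{2g_2}{g_1}\varepsilon^2,\qquad b_0=\frac{2f_2\nu^2}{f_1}\varepsilon^2,\qquad
a_2=\frac{s_2f_2\nu^2+f_1g_2}{m(m+3)}\varepsilon^2,\qquad b_2=\frac{s_2g_2+g_1f_2\nu^2}{m(m+3)}\varepsilon^2 .
\]
The product of the two equations for $k=1$ is
\[
s_1^2=\big[f_1+2f_2(b_0-b_2)-3f_3\nu^2\varepsilon^2\big]\big[g_1+2g_2(a_0+a_2)+3g_3\varepsilon^2\big]+O(\varepsilon^3).
\]
The terms in $f_2g_2$ cancel. We obtain $s_1^2/m=1+\varepsilon^2g_1[Q(g)-Q(f)]+O(\varepsilon^3)$, where
\[
Q(f)=\frac{3f_3}{f_1^2}-\frac{f_2^2}{f_1^3}\Big(4-\frac2{m+3}\Big)
=f_1^{-1}-f_1^{-3}+\frac{f_1^{-3}-2f_1^{-1}+f_1}{2(m+3)} .
\]
By (\ref{m}), $f_1^{-2}+(f_1g_1)^{-1}+g_1^{-2}=1+(m-15)/m^2$. Also $m^3+m^2-m+15=(m+3)(m^2-2m+5)$. Hence
\[
\frac{Q(g)-Q(f)}{g_1^{-1}-f_1^{-1}}=\frac{15-m}{m^2}-\frac{m^3+m^2-m+15}{2m^2(m+3)}=\frac{25-m^2}{2m^2}=-\frac{8I}{m^2}.
\]
Therefore
\begin{equation}
4\sinh^2\frac\mu2=m+\frac{8I\,g_1(g_1-f_1)}{m^2}\,\varepsilon^2+O(\varepsilon^3).
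\label{tw}
\end{equation}
Since $\kappa>1$ we have $g_1>f_1$, and so $\Theta\ne0$. \eop

Leclerc \cite{Lec} examines the same orbit by an expansion at weak coupling. Equation (\ref{tw}) confirms that the obstruction is nonzero there. It vanishes as $I\to0$, however, and does not reproduce the leading coefficient printed in the version of \cite{Lec} that we consulted. We do not use that expansion.

\section{Distortion along a word}\label{B}

\subsection{Boxes and charts}

By (F1), $\Lambda$ has Markov partitions by arbitrarily small, pairwise disjoint closed rectangles $U_a$, which we call boxes \cite{PT}. The set $\Lambda$ is the maximal invariant set in the interior $U$ of their union. When $TU_a$ meets $U_{a'}$ we write $a\to a'$. The intersection is then one strip that crosses $U_{a'}$ in the unstable direction, and its preimage crosses $U_a$ in the stable direction.

A \emph{word} is a path $u=a_0\to\cdots\to a_n$, of length $|u|=n\ge0$. In a product $uv$ the last letter of $u$ is identified with the first letter of $v$. Right-infinite words label the stable leaves of the boxes, and left-infinite words label the unstable leaves. We write $[u]$ for the set of right-infinite words that begin with $u$.

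Choose a continuous norm on $E^u$ that is expanded at every step. Normalize the stable direction so that the two unit vectors span unit area. At each point of $\Lambda$ take a real analytic area-preserving chart $(\xi,\eta)$ centered there, with these unit vectors as coordinate vectors. The charts can be taken from a compact family. At $p_*$ we use the chart (\ref{moser}).

Magnify all charts by the same large factor, and then take the boxes very small. Give each box the chart of one of its points of $\Lambda$, using $p_*$ for the box that contains it. For $a\to a'$, the map $T$ in these charts is holomorphic on a large complex bidisc and has Jacobian $-1$. It is as close as we wish to $(\xi,\eta)\mapsto(\rho_0\xi,-\eta/\rho_0)$, for some $\rho_0$ with $1+c\le|\rho_0|\le C$.

We describe orbits by mixed boundary data, as in \cite{Rugh}. Let $u$ be a word and $|\eta|,|\xi|<2$. The contraction principle gives a unique orbit through the charts of $u$, inside the bidiscs of radius $2$, with initial $\eta$-coordinate $\eta$ and final $\xi$-coordinate $\xi$. If the data lie in the bidisc of radius $1$ or $3/2$, so does the orbit. Let $A_u(\eta,\xi)$ be its initial $\xi$-coordinate and $B_u(\eta,\xi)$ its final $\eta$-coordinate, and put $J_u=\partial_\xi A_u$. The invariant cones and the conservation of area give
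\begin{equation}
|\partial_\eta A_u|,\ |\partial_\xi B_u|\le\tfrac14,\qquad \partial_\eta B_u=(-1)^{|u|}J_u .
\label{area}
\end{equation}

The function $J_u$ is a product of one-step contraction factors. The $k$-th factor depends on the $k$-th point of the orbit and on a slope there, and these vary by $O(\theta^k+\theta^{|u|-k})$ with the data. So $L_u=\ln[J_u/J_u(0,0)]$ is bounded uniformly in $u$. By Cauchy's estimate, all derivatives of $A_u,B_u,L_u$ are uniformly bounded on smaller bidiscs. With $r(u)=|J_u(0,0)|$ we have
\[
r(uv)\asymp r(u)r(v),\qquad c^{|u|}\le r(u)\le\theta^{|u|}.
\]
Moreover, $1/r(u)$ is comparable to the expansion along any orbit of $\Lambda$ that follows $u$.

\subsection{An almost additive function on words}

Define
\[
\mathcal R_u=J_u^{-1}\,\partial_\xi\partial_\eta L_u,\qquad R(u)=\mathcal R_u(0,0),\qquad \rho(u)=r(u)\,(1+|R(u)|).
\]

\begin{lemma}\label{add}
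On the closed unit bidisc, $\mathcal R_u=R(u)+O(1)$. Moreover, $R(uv)=R(u)+(-1)^{|u|}R(v)+O(1)$.
\end{lemma}

\pf Let $(\xi',\eta')$ be the point where $u$ ends and $v$ begins, as a function of the data $(\eta,\xi)$ of $uv$. Put $p=(\partial_\xi B_u)(\eta,\xi')$, $q=(\partial_\eta A_v)(\eta',\xi)$, $d=1-pq$ and $e=(-1)^{|u|}$. Implicit differentiation gives
\[
\partial_\xi(\xi',\eta')=(1,p)\,J_v/d,\qquad \partial_\eta(\xi',\eta')=(q,1)\,eJ_u/d,\qquad J_{uv}=J_uJ_v/d .
\]
All derivatives of $J_u$ are $O(r(u))$, and all derivatives of $J_v$ are $O(r(v))$. With (\ref{area}), it follows that each of $\xi',\eta',p,q$ has $\eta$-derivative $O(r(u))$ and $\xi$-derivative $O(r(v))$. Differentiating again, the mixed derivative is $O(r(u)r(v))$, first for $\xi',\eta'$ and then for $p,q$.

Apply $\partial_\xi\partial_\eta$ to $L_{uv}=L_u(\eta,\xi')+L_v(\eta',\xi)-\ln d+{\rm const}$. All terms are $O(r(u)r(v))$, except the two that contain the mixed derivatives of $L_u$ and $L_v$. Dividing by $J_{uv}$ gives
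\begin{equation}
\mathcal R_{uv}(\eta,\xi)=\mathcal R_u(\eta,\xi')+e\,\mathcal R_v(\eta',\xi)+O(1).
\label{comp}
\end{equation}
The error is holomorphic and bounded on the bidisc of radius $3/2$. Its gradient is therefore bounded on the unit bidisc.

Let $G_n$ be the largest modulus of a first derivative of $\mathcal R_u$ on the unit bidisc, for $|u|\le n$. Fix $k$. Differentiate (\ref{comp}) in $\xi$ with $|v|=k$, and in $\eta$ with $|u|=k$. Both give $G_n\le C\theta^kG_n+CG_k+C$. If $k$ is so large that $C\theta^k\le1/2$, this bounds $G_n$ uniformly. That is the first claim, and the second follows from (\ref{comp}). \eop

In particular $|R(v)|\le C|v|$. After increasing $\theta$ we get
\begin{equation}
c^{|v|+1}\rho(u)\le\rho(uv),\ \rho(vu)\le C\theta^{|v|}\rho(u).
\label{rho}
\end{equation}
Let $u_*$ be the loop of length two followed by $p_*$. In the chart (\ref{moser}),
\[
A_{u_*^k}=e^{-k\mu_0}\xi\,\big(1-k\Theta e^{-k\mu_0}\xi\eta+\cdots\big).
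\]
Hence
\begin{equation}
R(u_*^k)=-2k\Theta ,
\label{grow}
\end{equation}
where $\Theta\ne0$ is the twist in the magnified chart.

\subsection{Mixed differences}

A \emph{left piece} $y$ is either a word, started from $\eta=0$, or one of finitely many fixed \emph{initial arcs}. An initial arc is a smooth graph over $-1\le\xi\le1$ in the unit square of a chart, of slope at most $1/4$, carrying a smooth parameter $E$ with $dE/d\xi\ne0$. A \emph{right piece} $x$ is a word together with a final value $\xi\in[-1,1]$, taken to be $0$ if not specified.

Let $e^{-K(yux)}$ be the modulus of the derivative of the starting parameter with respect to the final $\xi$. The starting parameter is the initial $\xi$ for a word, and $E$ for an initial arc. Thus $K(u)=-\ln r(u)$.

\begin{lemma}\label{mixed}
Let $\Delta=K(yux)-K(y'ux)-K(yux')+K(y'ux')$. Let $\delta\eta$ be the difference of the $\eta$-coordinates of the orbits $yux$ and $y'ux$ at the start of $u$. Let $\delta\xi$ be the difference of the $\xi$-coordinates of $yux$ and $yux'$ at the end of $u$. Then
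\[
r(u)\big(c\,|R(u)\,\delta\eta\,\delta\xi|-C\big)\le|\Delta|\le C\rho(u).
\]
\end{lemma}

\pf Let $(\xi_0,\eta_0)$ and $(\xi_n,\eta_n)$ be the points at the two ends of $u$, and put $r=r(u)$. The left piece imposes a relation $\eta_0=b(\xi_0)$ and contributes a logarithmic derivative $g(\xi_0)$. The right piece likewise gives $\xi_n=\tilde b(\eta_n)$ and $\tilde g(\eta_n)$. Here $|b'|,|\tilde b'|\le1/4$, while $b'',\tilde b'',g',\tilde g'$ are uniformly bounded. The chain rule gives
\[
-K=g(\xi_0)+\ln|J_u(\eta_0,\xi_n)|+\tilde g(\eta_n)
-\ln\big[(1-b'\partial_\eta A_u)(1-\tilde b'\partial_\xi B_u)-b'\tilde b'J_u\partial_\eta B_u\big].
\]
The last term in the bracket is $O(r^2)$.

Changing the right piece moves $\xi_0$, $\eta_0$ and $\partial_\eta A_u$ by $O(r)$. Changing the left piece moves $\xi_n$, $\eta_n$ and $\partial_\xi B_u$ by $O(r)$. So every term except $\ln|J_u|$ contributes $O(r)$ to $\Delta$. Since $L_u$ has bounded gradient,
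\[
\Delta=\pm\iint J_u\mathcal R_u\,d\eta\,d\xi+O(r),
\]
where the integral is over a rectangle with sides $|\delta\eta|$ and $|\delta\xi|$. On this rectangle $J_u$ has constant sign and $|J_u|\asymp r$. Lemma~\ref{add} finishes the proof. \eop

For a right-infinite word $x=a_0a_1\cdots$ and an initial arc $j$ in the chart $a_0$, define
\[
\tau(x)=\lim_{k\to\infty}[K(a_0\cdots a_k)-K(a_1\cdots a_k)],\qquad
\phi_j(x)=\lim_{k\to\infty}[K(ja_0\cdots a_k)-K(a_0\cdots a_k)].
\]
For a function $f$ of right-infinite words put
\[
[f]=\sup_u\ \sup_{x,x'\in[u]}|f(x)-f(x')|/\rho(u).
\]
By Lemma~\ref{mixed} and (\ref{rho}), the limits exist, and $[\tau]$ and $[\phi_j]$ are finite. In particular these functions are H\"older continuous.

Let $\tau_n$ be the sum of $\tau$ over the first $n$ shifts. On $[u]$ we have $\tau_{|u|}=-\ln r(u)+O(1)$. So $P(t)$ is the pressure of $-t\tau$, and
\begin{equation}
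\sum_{|u|=n}r(u)^t\asymp e^{nP(t)}.
\label{sum}
\end{equation}
Apply Lemma~\ref{mixed} twice, with middle words $yv$ and $v$. For words $y,v$, any $x\in[v]$ and any final value $\xi$, this gives
\begin{equation}
K(jyv\xi)=K(v\xi)+\phi_j(yx)+\tau_{|y|}(yx)+O(\rho(v)).
\label{split}
\end{equation}

\begin{lemma}\label{uni}
There is $n_0$ with the following property. For every word $u$ and every $n\ge n_0$, there are words $y,y'$ of length $n$ leading into $u$, and $x,x'\in[u]$, such that $\psi(\cdot)=\tau_n(y\,\cdot)-\tau_n(y'\,\cdot)$ satisfies
\[
c\rho(u)\le|\psi(x)-\psi(x')|\le C\rho(u).
\]
\end{lemma}

\pf For $x,x'\in[\tilde u]$, the difference $\psi(x)-\psi(x')$ is a limit of mixed differences with middle word $\tilde u$. This gives the upper bound.

By mixing, there is $k_0$ such that each letter has two different incoming words and two different outgoing words of length $k_0$. Let $y,y'$ end in the two incoming words. Let $x,x'$ continue $\tilde u$ by the two outgoing words. For large $n$, the orbits at the ends of $\tilde u$ are uniformly close to orbits in $\Lambda$ with the same itineraries. Two points of $\Lambda$ on a common stable leaf, whose pasts differ within $k_0$ steps, have $\eta$-coordinates at least $c$ apart. The same holds for $\xi$ on a common unstable leaf. So $|\delta\eta|,|\delta\xi|\ge c$. Lemma~\ref{mixed} then gives $|\psi(x)-\psi(x')|\ge c\rho(\tilde u)$, provided that $|R(\tilde u)|$ exceeds a fixed constant $M$.

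It remains to extend $u$ to such a $\tilde u$ by boundedly many letters, since (\ref{rho}) then gives $\rho(\tilde u)\ge c\rho(u)$. Join $u$ to the letter of $p_*$ by a word $v$ of bounded length. Either $|R(uv)|>M$, or else Lemma~\ref{add} and (\ref{grow}) give $|R(uvu_*^k)|\ge2k|\Theta|-M-C$. This exceeds $M$ for a fixed $k$. \eop

\section{Cells, gaps and bands}\label{C}

\subsection{Cells and gaps}

We first confine the relevant orbits. Suppose that the maximum of $|x_k|$ along an orbit segment exceeds $1$ and is attained at an index $k$ with two predecessors. Suppose also that $k$ has two successors, or that $|x_{k+1}|\le1$. The recursion $2x_kx_{k\pm1}=x_{k\pm2}+x_{k\mp1}$ then gives $|x_{k\pm1}|\le1$. On $S$ we have
\[
(x_k-x_{k-1}x_{k+1})^2=I+(1-x_{k-1}^2)(1-x_{k+1}^2),
\]
so $|x_k|\le1+\sqrt I$. Consequently one compact set $\mathcal C$ contains:
\begin{itemize}
\item the forward orbits of $\gamma(\Sigma)$;
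\item the segments $\gamma(E),\dots,T^{\ell-1}\gamma(E)$ for all $\ell$ and all $E\in\Sigma_\ell$;
\item the backward orbits of the points of the unstable lamination that have $|x|\le1$.
\end{itemize}
By compactness, for large $N$ every point whose orbit stays in $\mathcal C$ from time $-N$ to time $N$ lies in $U$.

Increase $N$, and apply (F3) and the inclination lemma on the compact set $\Sigma$. We obtain finitely many disjoint closed energy intervals $\mathcal E(j)$ whose interiors cover $\Sigma$. Each is mapped by $T^N\gamma$ onto an arc that crosses a box and is $C^1$-close to an unstable leaf. These arcs extend to initial arcs in the sense of Appendix~\ref{B}.

For a word $u$ starting at the box of $j$, the cell $\mathcal E(j,u)$ is the set of $E\in\mathcal E(j)$ for which $T^N\gamma(E)$ follows the boxes of $u$. Its generation is $|u|$. The map $T^{N+|u|}\gamma$ sends it onto an arc $\Gamma(j,u)$ that crosses the last box. This arc is a graph over $\xi$, with
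\begin{equation}
|dE/d\xi|=e^{-K(ju\xi)}\asymp r(u),\qquad |d^2E/d\xi^2|\le C|dE/d\xi| .
\label{dE}
\end{equation}
By (\ref{area}), graphs with the same last $m$ letters are $O(\theta^m)$-close in $C^1$. By mixing, every unstable leaf is a limit of such graphs.

A gap of generation $|u|$ in $\mathcal E(j,u)$ has its endpoints in two adjacent cells of the next generation. The endpoints are the extreme points of $\Sigma$ in those cells. On $\Gamma(j,u)$ they are therefore cut out by two stable leaves, which depend only on the last letter of $u$ and on the two letters that continue it. These leaves are a positive distance apart and are transverse to the graphs. Together with (\ref{dE}), this proves Lemma~\ref{cells}(a).

\subsection{Bands}

Let $\mathcal X$ be the first coordinate of $T^N$, and put $\ell_0=2N+1$. If $|u|=\ell-\ell_0$, then $x_\ell(E)=\mathcal X$ on $\Gamma(j,u)$.

Any limit point of the sets $\Sigma_\ell$ has its forward orbit in $\mathcal C$, and so lies in $\Sigma$. For large $\ell$, each band therefore lies in some $\mathcal E(j)$. Its images stay in $U$ from time $N$ to time $\ell-1-N$. Being connected, it lies in one cell of generation $\ell-\ell_0$.

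\begin{lemma}\label{trans}
On every unstable leaf of a box, the set $\{|\mathcal X|\le1\}$ avoids the endpoints of the leaf, and $d\mathcal X/d\xi\ne0$ on this set.
\end{lemma}

\pf A point of this set has its orbit in $\mathcal C$ up to time $N$. It lies in $U$, so it is not an endpoint.

Suppose that $|\mathcal X|=1$. The set $S\cap\{x=\pm1\}$ consists of four lines, along which $dx$ does not vanish on $S$ because $I>0$. The reflection $(x,y,z)\mapsto(z,y,x)$ conjugates $T$ to $T^{-1}$. It sends the line $\gamma$ of the diagonal model with $\lambda=2\sqrt I$ to one of the four lines. The sign symmetries produce the other three. By (F3), all four are transverse to the unstable lamination. So $d\mathcal X/d\xi\ne0$.

Suppose that $|\mathcal X|<1$ at $\xi_0$. The polynomials $x_\ell\pm1$ have only real zeros, so Laguerre's inequality gives $(x_\ell\pm1)x_\ell''\le(x_\ell')^2$. Hence $(1-|x_\ell|)|x_\ell''|\le(x_\ell')^2$. By (\ref{dE}), the graphs $\Gamma(j,u)$ near the leaf satisfy $|d^2\mathcal X/d\xi^2|\le C|d\mathcal X/d\xi|$ on a fixed neighborhood of $\xi_0$. Gronwall's inequality gives $|\mathcal X'(\xi)|\le C|\mathcal X'(\xi_0)|$ there, and this passes to the leaf.

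If $\mathcal X'(\xi_0)=0$, then $x$ is constant on an arc of an unstable manifold. By analyticity it is constant on the whole manifold, whose closure contains $\Lambda$ by mixing. This is impossible, since $x$ takes the values $0$ and $\sqrt{1+I}$ on $\Lambda$. \eop

The family of leaves is compact. By Lemma~\ref{trans} and the implicit function theorem, there is $m_0$ with the following properties.
\begin{itemize}
\item For $|u|\ge m_0$, the number of components of $\{|\mathcal X|\le1\}$ on $\Gamma(j,u)$ depends only on the last $m_0$ letters of $u$.
\item Each component is mapped monotonically onto $[-1,1]$, so it is one band, and its $\xi$-length is at least $c$.
\item Its endpoints move by $O(\theta^m)$ when the last $m\ge m_0$ letters are kept fixed.
\end{itemize}
Since $\Sigma_\ell$ is not empty, some word of length $m_0$ carries a band. By mixing, every word can be extended to end in this one in exactly $M_0$ steps, for a fixed $M_0$. This proves Lemma~\ref{cells}(b).

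\subsection{Lengths}

Bands and gaps are now described in the same way. Each has a label $(j,u,k)$, where $k$ runs over a finite set, possibly empty, that is determined by the last $m_0$ letters of $u$.

Write $u=yv$ with $|v|\ge m_0$. Fix $x_v\in[v]$ and an unstable leaf whose past ends in $v$. Let $W_k(v)\asymp r(v)$ be the integral of $|J_v(0,\xi)|$ over the $k$-th $\xi$-interval on that leaf. Integrating (\ref{dE}) and using (\ref{split}), we find that the band or gap has length
\begin{equation}
W_k(v)\,\exp\big[-\phi_j(yx_v)-\tau_{|y|}(yx_v)+O(\theta^{|v|})\big].
\label{length}
\end{equation}

\section{Transfer operators and proof of Proposition~\ref{Z}}\label{D}

On functions of right-infinite words let
\[
\mathcal L_\zeta f(x)=\sum_{|y|=1}e^{-\zeta\tau(yx)}f(yx),\qquad \zeta=t+i\omega .
\]
We use the following standard facts about H\"older potentials on a mixing subshift (\cite{PP}, Chapters 2--4).
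\begin{itemize}
\item The operator $\mathcal L_t$ has the simple isolated leading eigenvalue $e^{P(t)}$. Its eigenfunction is $h_t=\lim e^{-nP(t)}\mathcal L_t^n1>0$.
\item For small $\omega$, $\mathcal L_\zeta^n=e^{nP(\zeta)}\Pi_\zeta+O(e^{n(P(t)-\epsilon)})$, with a holomorphic projection $\Pi_\zeta$.
\item The spectral radius of $\mathcal L_\zeta$ is at most $e^{P(t)}$. Equality requires a continuous $F$ with $|F|=1$ such that $e^{-i\omega\tau}F$ is a constant multiple of $F$ composed with the shift.
\item $P''>0$ unless $\tau$ is cohomologous to a constant.
\end{itemize}

Equality cannot occur for $\omega\ne0$. It would give $e^{-i\omega\psi(x)}=F(y'x)/F(yx)$ in Lemma~\ref{uni}. By continuity of $F$, we would have $e^{i\omega[\psi(x)-\psi(x')]}\to1$ as $n\to\infty$. This contradicts that lemma for a word $u$ with $C|\omega|\rho(u)<1$. In particular $\tau$ is not cohomologous to a constant, and $\sigma^2(t)>0$.

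\begin{lemma}\label{dolg}
For $t$ in a compact interval and $|\omega|\ge\omega_0>0$,
\[
\|\mathcal L_\zeta^mf\|_\infty\le C|\omega|^Ce^{m(P(t)-\epsilon)}\big(\|f\|_\infty+[f]\big).
\]
\end{lemma}

\pf For bounded $|\omega|$ this follows from the strict bound on the spectral radius and from compactness. For large $|\omega|$ we follow Dolgopyat's scheme \cite{Dol}, with $\rho(u)$ in place of the diameter of $[u]$. We detect cancellation by a variance, as in \cite{DJ}. All constants are uniform in $t$.

\emph{Normalization.} For words $y$ of a length $n$ to be fixed, put $p_y(x)=e^{-t\tau_n(yx)-nP(t)}h_t(yx)/h_t(x)$. Then $\sum_yp_y=1$. Define
\[
F_y(x)=e^{-i\omega\tau_n(yx)}f(yx),\qquad f_1=\sum_yp_yF_y,\qquad H_1(x)=\sum_yp_y(x)H(yx).
\]
The map $H\mapsto H_1$ preserves integrals with respect to the Gibbs measure $\mu_t$ of $-t\tau$. By (\ref{rho}), $[\tau_n(y\,\cdot)]$ is bounded independently of $n$, and hence $[\ln h_t]$ is finite. So there is $C_1$, independent of $n$, with
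\[
[\tau_n(y\,\cdot)]\le C_1,\qquad [\ln p_y]\le C_1,\qquad \rho(yu)\le C_1\theta^n\rho(u).
\]

Call a pair $(f,H)$ \emph{$A$-regular} if $H>0$ and $|f|^2\le H$, and if
\[
|f(x)-f(x')|\le A|\omega|\rho(u)\sqrt{H(x)},\qquad |\ln H(x)-\ln H(x')|\le A|\omega|\rho(u)
\]
whenever $x,x'\in[u]$ and $|\omega|\rho(u)\le1$. Suppose that $(f,H)$ is $A$-regular, with $A\ge1$ and $C_1A\theta^n\le1$. Termwise estimates and the Cauchy-Schwarz inequality show that $(f_1,H_1)$ is $C_2$-regular, where $C_2$ depends only on $C_1$. We fix $A=2C_2+1$.

\emph{Cancellation.} Partition the right-infinite words into \emph{blocks} $[u]$, where $u$ is the shortest prefix with $|\omega|\rho(u)\le\epsilon_0$. Here $\epsilon_0\le1$ is fixed so that the phase $|\omega||\psi(x)-\psi(x')|$ in Lemma~\ref{uni} is at most $1$. For large $|\omega|$, (\ref{rho}) gives $|\omega|\rho(u)\ge c\epsilon_0$ on each block. We claim that, for suitable $n$ and $\delta_0>0$, each block contains a point at which $|f_1|^2\le(1-\delta_0)H_1$.

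Suppose not, and take $y,y',x,x'$ from Lemma~\ref{uni}. At both $x$ and $x'$,
\[
\sum_yp_y\Big(|F_y-f_1|^2+H(y\,\cdot)-|F_y|^2\Big)=H_1-|f_1|^2<\delta_0H_1 .
\]
Every summand is nonnegative, and $p_y\ge c^n$. Put $e_1=(\delta_0c^{-n})^{1/2}$ and suppose that it is small. At both points we then have $F_y=f_1[1+O(e_1)]$ and $H(y\,\cdot)\le2|F_y|^2$, and likewise for $y'$. Regularity now gives $f(yx')/f(yx)=1+O(A\theta^n|\omega|\rho(u))$, and likewise for $y'$. Comparing $F_y/F_{y'}$ at $x$ and at $x'$, we get
\[
e^{i\omega[\psi(x)-\psi(x')]}=1+O(e_1)+O\big(A\theta^n|\omega|\rho(u)\big).
\]
The phase has modulus between $c|\omega|\rho(u)$ and $1$. This is a contradiction if $n$ is fixed large and $\delta_0$ is then fixed small.

\emph{Iteration.} By $C_2$-regularity and (\ref{rho}), the bound $|f_1|^2\le(1-\delta_0/2)H_1$ holds on a subset $[uv]$ of each block $[u]$, with $|v|$ a fixed constant. Let $V$ be the union of these subsets, one for each block, and put $H_2=(1-\delta_11_V)H_1$.

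If $1_V$ is not constant on a set $[u']$, then $u'$ is a prefix of one of the words $uv$. So $|\omega|\rho(u')\ge c$. For a small fixed $\delta_1\le\delta_0/2$, the pair $(f_1,H_2)$ is therefore $A$-regular. The Gibbs property gives $\mu_t[uv]\ge c\mu_t[u]$, and $H_1$ varies by a bounded factor on each block. Hence
\[
\int H_2\,d\mu_t\le(1-c\delta_1)\int H\,d\mu_t .
\]

Start from $f/h_t$ and the constant $H=(\|f/h_t\|_\infty+[f/h_t])^2$, and iterate $k$ times. The resulting majorant has integral at most $(1-c\delta_1)^kH$. It varies by a bounded factor on each block. A block has $|u|\le C\ln|\omega|$, so its measure is at least $|\omega|^{-C}$. The supremum of the majorant is thus at most $C|\omega|^C(1-c\delta_1)^kH$. This proves the lemma for $m=kn$. The remaining steps, fewer than $n$, cost a bounded factor. \eop

\noindent{\it Proof of Proposition~\ref{Z}.} For bands, shifting the index by $\ell_0$ only changes $C_B$ by a nonzero holomorphic factor. So in both cases we may take $Z_n$ to be the sum over labels with $|u|=n$.

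Let $f_\zeta=\sum_je^{-\zeta\phi_j}$, where each term is set to zero on words that do not start at the box of $j$. Then $\|f_\zeta\|_\infty+[f_\zeta]\le C(1+|\omega|)$. For large $n$ and any $m$ with $n/3\le m\le2n/3$, Eqs.~(\ref{length}) and (\ref{sum}) give
\begin{equation}
Z_n(\zeta)=\sum_{|v|=m}\sum_kW_k(v)^\zeta\,\big(\mathcal L_\zeta^{n-m}f_\zeta\big)(x_v)+O\big((1+|\omega|)\,\theta^me^{nP(t)}\big).
\label{Zn}
\end{equation}
Since $\sum W_k(v)^t\le Ce^{mP(t)}$, Lemma~\ref{dolg} proves (\ref{large}).

For small $\omega$, Eq.~(\ref{Zn}) becomes
\[
Z_n(\zeta)=e^{(n-m)P(\zeta)}c_m(\zeta)+O(e^{n(P(t)-\epsilon)}),\qquad c_m(\zeta)=\sum_{v,k}W_k(v)^\zeta(\Pi_\zeta f_\zeta)(x_v).
\]
Take $\omega_0$ so small that ${\rm Re}\,P(\zeta)\ge P(t)-\epsilon/2$. Using the same $m$ for $n$ and $n+1$, we see that consecutive terms of $Z_n(\zeta)e^{-nP(\zeta)}$ differ by $O(e^{-n\epsilon/2})$. They converge at this rate to a holomorphic limit $C_\bullet(\zeta)$. This proves (\ref{small}).

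Finally, some word of length $m_0$ carries a band, and some letter has two continuations and so carries a gap. By mixing and (\ref{sum}), $Z_n(t)\ge c\,e^{nP(t)}$ in both cases. Hence $C_\bullet(t)>0$. \eop

\end{document}
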